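\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[hmargin=3.1cm,vmargin=3.2cm]{geometry}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\g}{\mathfrak g}
\newcommand{\K}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\Sy}{\mathfrak S}
\newcommand{\ba}{\mathbf a}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\Pol}{\mathrm{Pol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\res}{\operatorname{res}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\title{Moments of cuspidal $L$-functions of arbitrary degree over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Conrey--Farmer--Keating--Rubinstein--Snaith prediction, with a power saving, for the $2k$th harmonic moment of the standard $L$-functions of cusp forms on $\GL_r$ over $\F_q(T)$, as the conductor at infinity grows. Here $r\geq2$ and $k\geq1$ are arbitrary, and $q$ is fixed, prime to $r$, and large in terms of $r$ and $k$. This family comes with no parameter space whose homology could stabilise. We use instead a stability property of vanishing cycles on spaces of Higgs fields.
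\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{Two forms of the main theorem}

Together, the papers \cite{BDPW} and \cite{MPPRW} establish the moment conjecture of \cite{CFKRS,AK} for quadratic $L$-functions over $\F_q(T)$, when $q$ is large in terms of the order of the moment. They use that the family is the set of $\F_q$-points of a moduli space, so that the moments are traces of Frobenius on its twisted homology. Families of cusp forms defined by local conditions have no known description of this kind. In this paper we prove the conjecture for such a family, in every rank.

Let $F=\F_q(T)$ and $F_\infty=\F_q((T^{-1}))$, and fix $r\geq2$. For $N\geq1$ prime to $r$, let $\mathcal F_N$ be the set of cuspidal automorphic representations $\pi$ of $\GL_r(\A_F)$ such that
\begin{enumerate}[(i)]
\item $\pi$ is unramified at every finite place;
\item $\pi_\infty$ is supercuspidal with conductor exponent $N+2r$;
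\item the central character of $\pi$ is trivial on $T\in F_\infty^\times$.
\end{enumerate}
This finite set is an analogue of the set of eigenforms of level one and large weight. Condition (iii) only normalises the twist by $|\det|^{it}$, over which we will integrate. Each $L(s,\pi)$ is a polynomial of degree $N$ in $q^{-s}$. As \cite{CFKRS} do for modular forms, we count $\pi$ with its harmonic weight
\[\omega_\pi=\Big(\operatorname*{Res}_{s=1}\prod_PL(s,\pi_P\times\tilde\pi_P)\Big)^{-1}.\]
Throughout, $P$ runs over monic irreducible polynomials and $|P|=q^{\deg P}$.

\begin{thm}\label{thmA}
For $r\geq2$ and $k\geq1$ there are $\eta>0$ and $q_0$ with the following property. If $q\geq q_0$ is prime to $r$, then there is a polynomial $Q$ of degree $k^2$ such that
\[\frac{1}{\sum_{\pi\in\mathcal F_N}\omega_\pi}\sum_{\pi\in\mathcal F_N}\omega_\pi\,\frac{\log q}{2\pi}\int_0^{2\pi/\log q}|L(\tfrac12+it,\pi)|^{2k}\,dt=Q(N)+O_{q,r,k}(q^{-\eta N})\]
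for all $N$ prime to $r$. The leading coefficient of $Q$ is
\[\prod_{j=0}^{k-1}\frac{j!}{(j+k)!}\cdot\prod_P(1-|P|^{-1})^{k^2}\int_{U(r)}|\det(1-|P|^{-1/2}g)|^{-2k}\,dg.\]
\end{thm}

We deduce this from the version with shifts. Write $\mathcal L(q^{1/2-s},\pi)=L(s,\pi)$, and for $x=(x_1,\dots,x_{2k})$ put
\[M_N(x)=\frac1{\sum\omega_\pi}\sum_{\pi\in\mathcal F_N}\omega_\pi\int_{U(1)}\prod_{l\leq k}\mathcal L(\zeta x_l,\pi)\prod_{l>k}\mathcal L(\zeta^{-1}x_l,\tilde\pi)\,d\zeta.\]
The diagonal term of the recipe of \cite{CFKRS} is
\[D(x)=\prod_P\int_{U(r)}\prod_{l\leq k}\det(1-x_l^{\deg P}|P|^{-1/2}g)^{-1}\prod_{l>k}\det(1-x_l^{\deg P}|P|^{-1/2}g^{-1})^{-1}\,dg.\]
Expanding the Euler factors shows that $D(x)=A(x)\prod_{l\leq k<l'}(1-x_lx_{l'})^{-1}$, with $A$ holomorphic for $|x_l|<q^{1/4}$.

A \emph{colour} is a subset $S\subset\{1,\dots,2k\}$ with as many elements $\leq k$ as $>k$. There are $\nu=\binom{2k}k$ colours. Put $x_S=\prod_{l\in S}x_l$. Let $x^S$ be obtained from $x$ by matching the elements of $S$ in pairs $l\leq k<l'$, and replacing each $(x_l,x_{l'})$ by $(x_{l'}^{-1},x_l^{-1})$.

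\begin{thm}\label{thmB}
Under the hypotheses of Theorem \ref{thmA}, and uniformly for $q^{-\eta/4k}\leq|x_l|\leq q^{\eta/4k}$,
\[M_N(x)=\sum_Sx_S^N\,D(x^S)+O_{q,r,k}(q^{-\eta N}).\]
The sum is over all colours, and its singularities are removable.
\end{thm}

\subsection{Earlier work}

Over $\mathbb Q$, asymptotics in families of cusp forms cut out by local conditions are known for moments of low order. Examples on $\GL_2$ are the fourth moment in prime level \cite{KMV} and the sixth moment for $\Gamma_1$ \cite{CL}. We know of no earlier result for moments of arbitrary order in such a family of rank at least two, over any global field.

Over function fields the closest work, besides \cite{BDPW,MPPRW} and the extension to ratios in \cite{Wang}, is that of Sawin. In \cite{Saw1} he derives the moment conjecture for the $\GL_1$ analogue of our family from a cohomological vanishing hypothesis. He remarks there that in higher rank even the equidistribution theory as $q\to\infty$, which his method presupposes, is missing. In \cite{Saw2}, following Hast--Matei \cite{HM}, he treats unbalanced moments on $\GL_1$ by showing that a certain singular locus is small. We also study a singular locus. Ours is large, and it produces the main term.

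\subsection{The method}

A Petersson formula turns each coefficient of $M_N$ into an exponential sum. Its variables are a chain of lattices and a matrix $\varphi$ of polynomials, which may be thought of as a Higgs field. The sum is computed by vanishing cycles on the critical locus. Outside a set of codimension proportional to $N$, these have a simple structure: each simple root of $w=\det\varphi$ contributes a choice of colour, and the multiple roots contribute a complex which we never compute.

One cannot simply sum over the strata defined by the multiplicities of $w$, because vanishing cycles are mixed and deep strata may carry classes of high weight. Instead we let the simple roots of $w$ escape to infinity while keeping the multiple roots finite. The resulting complex has no cohomology in a linear range of top degrees. It is also built from the exponential sums for $N,N-1,N-2,\dots$, whose weights are bounded by Deligne's theorem. This gives an approximate linear recurrence in $N$, whose characteristic roots are the $x_S$.

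Several ideas are borrowed. The auxiliary complex plays the role of the $\mathcal K$-complex of \cite{EVW} and of the derived indecomposables in \cite{MPPRW}. The passage from a linear range to a fixed large $q$, by exponential bounds on Betti numbers, is as in \cite{EVW,Saw1,BDPW}. That Whittaker coefficients are microlocal data along the Kostant section is a principle from the geometric Langlands programme \cite{FR,NT}. Our test vectors at infinity are variants of the explicit Whittaker functions of \cite{PS}.

\subsection{Sharpness}

We obtain $\eta=1/(48kr(\nu+4))$, which is surely far from optimal. As in \cite{MPPRW}, the bound $q_0$ grows with $k$, so we do not get all moments for a single $q$. We also do not remove the harmonic weights.

\section{A general theorem for producing recurrences}\label{sec2}

This section contains the stability argument, in axiomatic form. It does not involve automorphic forms.

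\subsection{Formulation}

Schemes are of finite type over $\F_p$, and cohomology is taken over $\overline\F_p$. We fix $\ell\neq p$ and $\Lambda=\overline{\mathbb Q}_\ell\cong\mathbb C$, and work in the stable $\infty$-category of constructible complexes, with all functors derived. A Frobenius eigenvalue $\lambda$ has weight $2\log_p|\lambda|$. We write $K\langle n\rangle=K(n)[2n]$, and $K_Z$ for the restriction of $K$ to a locally closed set $Z$, extended by zero. The \emph{height} of $K$ is $\max_i(i+2\dim\operatorname{supp}\mathcal H^iK)$. Compactly supported cohomology vanishes in degrees above the height.

Complexes carry an auxiliary grading by $\mathbb N^{2k}$, with finitely many nonzero pieces, which is additive under tensor product. For a graded complex $K$ of Frobenius modules and a power $q$ of $p$, the alternating trace of $\mathrm{Frob}_q$ is then a polynomial $\tr_qK\in\mathbb C[x_1,\dots,x_{2k}]$. Let $V$ be the vector space with basis the colours, graded so that $\tr_qV=\sum_Sx_S$.

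We regard a nonzero polynomial of degree $\leq N$ as having $N$ roots in $\mathbb P^1$. Let $\Pol_N^c$ be the space of those with at least $N-c$ distinct finite roots. Let $O_N^c\subset\Pol_N^c$ be the open subset where the degree is $N$. Any $w\in\Pol^c_N$ factors as $w=w_1w_2$, where $w_2$ is monic and collects the multiple finite roots with their multiplicities. Note that $\deg w_2\leq2c$, and that $w$ has at least $N-2c$ simple finite roots.

Let $\Conf_j\subset\Gm^j$ be the locus of distinct coordinates, $\iota:\Gm^j\to\A^j$ the inclusion, and $C_j$ the stalk of $\iota_*\Lambda_{\Conf_j}$ at the origin. Let $B'$ be a smooth variety and $\cP$ a complex on $B'\times O_N^c$. For $0\leq j\leq c$ we define an $\Sy_j$-equivariant complex $\partial_j\cP$ on $B'\times O^{c-j}_{N-j}$ as follows. Pull back along
\[B'\times O_{N-j}^{c-j}\times\Gm^j\longrightarrow B'\times O_N^c,\qquad(\varphi',w',\epsilon)\longmapsto\Big(\varphi',\,w'\prod_i(1-\epsilon_iT)\Big),\]
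tensor with $\Lambda_{\Conf_j}$, apply $\iota_*$, and restrict to $\epsilon=0$. Finally, define polynomials $\beta_j$ in $x$ by
\begin{equation}\label{beta}
\sum_{j\geq0}\beta_jz^j=\prod_{P\neq T}\Big(1+\sum_S(x_Sz/q)^{\deg P}\Big)^{-1}.
\end{equation}

\begin{thm}\label{general}
Let $c\geq1$ and $N\geq3k(\nu+4)c$, and put $b=\dim B'+N+1$. Let $K^{(0)},\dots,K^{(c)}$ be complexes of Frobenius modules in degrees $\leq0$, whose $i$th cohomology has weights $\leq i$. Assume:
\begin{enumerate}[(I)]
\item $\dim\operatorname{supp}\mathcal H^i\cP\leq-b-i$ for all $i$.
\item For each $s$, consider the space of $(\varphi',w_1,w_2)$ as above, with $\deg w_2=s$ and an ordering of the roots of $w_1$. There the pullback of $\cP$ is $\Sy_{N-s}$-equivariantly isomorphic to $\rho^*\mathcal G\otimes V^{\otimes(N-s)}$ for some complex $\mathcal G$, where $\rho=(\varphi',\,w_2,\,w_1\bmod w_2^k)$.
\item For $0\leq j\leq c$ there is an equivariant isomorphism $\partial_j\cP\cong\cP_j\otimes C_j\otimes V^{\otimes j}\langle j\rangle$, where $\Sy_j$ acts trivially on $\cP_j$, and $H^i_c(\cP_j)\cong H^i(K^{(j)})$ for $i>j-c$.
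\end{enumerate}
Then the coefficients of $\sum_{j=0}^c\beta_j\tr_qK^{(j)}$ are $O(q^{\nu+(1-c)/4})$ as $q\to\infty$ through powers of $p$.
\end{thm}

The implied constant may depend on all the data.

\subsection{The complexes at infinity}

We use the following resolution \cite{Get,Pet}. For a separated scheme $C$, the constant sheaf on the locus of distinct coordinates in $C^n$, extended by zero, has an $\Sy_n$-equivariant resolution whose term in degree $t$ is
\begin{equation}\label{OS}
\bigoplus_\Pi E_\Pi\otimes\Lambda_{\Delta_\Pi}.
\end{equation}
Here $\Pi$ runs over set partitions with $n-t$ blocks, $\Delta_\Pi\cong C^{n-t}$ is the corresponding diagonal, and $E_\Pi$ is the top cohomology of the interval below $\Pi$ in the partition lattice. Permutations of the singleton blocks act trivially on $E_\Pi$. There are at least $n-2t$ singleton blocks.

\begin{lem}\label{Bj}
The complex $\mathcal B_j=(C_j\otimes V^{\otimes j})^{\Sy_j}\langle j\rangle$ lies in degrees $[-2j,-j]$ and has weights $\leq2\nu-j$. Moreover $\tr_q\mathcal B_j=\beta_j$.
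\end{lem}

\begin{proof}
By \eqref{OS}, $C_j$ is an iterated extension of the complexes $E_\Pi\otimes H^{\otimes\Pi}[-t]$, where $H=\Lambda\oplus\Lambda(-1)[-1]$. These lie in degrees $[0,j]$. In an $\Sy_j$-invariant class, at most one singleton of each colour carries the odd class of $H$. There are at most $j/2$ other blocks. So the weights are at most $2\nu+j$ before twisting, which gives the first claim.

For a variety $C$, the same resolution expresses the graded count of unordered coloured configurations of $j$ points of $C$ as a universal polynomial in the numbers $\#C(\F_{q^n})$. The generating series of these counts is $\prod_P(1+\sum_S(x_Sz)^{\deg P})$, over the closed points of $C_{\F_q}$. The numbers of closed points of each degree are arbitrary, and are linear in the $\#C(\F_{q^n})$. Hence negating all the variables inverts the series. Now $q^j\tr_q\mathcal B_j$ is the value of the universal polynomial at the numbers $\tr_{q^n}H=-\#\Gm(\F_{q^n})$.
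\end{proof}

\subsection{Proof of Theorem \ref{general}}

\subsubsection{The boundary condition}
Let $X$ be the space of $(\varphi',w)\in B'\times\Pol_N^c$ with an ordering $\alpha_1,\dots,\alpha_N\in\mathbb P^1$ of the roots of $w$. Let $\iota:X^\circ\to X$ be the locus where all roots are finite. For a graph $\Gamma$ on $\{1,\dots,N\}$, let $X_\Gamma$ be the locus where $\alpha_i=\alpha_{i'}$ for every edge $ii'$. Let $X_\Gamma^\infty$ be the locus where $\alpha_i=\alpha_{i'}=\infty$ for every edge. For a complex $K$ on $X^\circ$, restriction maps make
\[\Gamma\longmapsto\big(\iota_*(K_{X_\Gamma})\big)_{X_\Gamma^\infty}\]
into a cubical diagram. Let $\mathcal J(K)$ be its total fibre. The functor $\mathcal J$ is exact and $\Sy_N$-equivariant, and it has a natural map to $\iota_*$.

Let $X_I$ be the locus where $\alpha_i=\infty$ exactly for $i\in I$. Only graphs with all edges inside $I$ contribute on $X_I$. Therefore
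\begin{equation}\label{stalk}
\mathcal J(K)|_{X_I}\cong\iota_*\big(K_{\{\alpha_i,\ i\in I,\ \text{distinct}\}}\big)\big|_{X_I}.
\end{equation}
We pull $\cP$ back to $X^\circ$ and put $\widetilde K=R\Gamma_c(X,\mathcal J(\cP))^{\Sy_N}$.

\subsubsection{The vanishing line}

\begin{prop}\label{vanish}
$H^i(\widetilde K)=0$ for $i>-c$.
\end{prop}

\begin{proof}
By exactness we may replace $\cP$ by its extension by zero from the stratum where $\deg w_2=s$ and $w$ has exactly $N-e$ distinct roots. Put $n=N-s$ and $h=ks$. Then $N\geq(\nu+4)(h+c)$. The stratum has dimension $b-e$, so by (I) our complex has height $\leq-e$.

On $X^\circ$ it is a direct sum, indexed by the set $J$ of indices of multiple roots. Consider one summand. If $I\cap J\neq\emptyset$, then at every point of its support near $X_I$, two of the $\alpha_i$ with $i\in I$ coincide. So \eqref{stalk} vanishes. If $I\cap J=\emptyset$, then \eqref{stalk} shows that $\mathcal J\to\iota_*$ is an isomorphism on $X_I$.

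After taking invariants under permutations of $J$, we are thus working on the space of $(\varphi',w_2,w_1,\alpha_1,\dots,\alpha_n)$. Here $w_2$ is monic of degree $s$, and $w_1\neq0$ has degree $\leq n$ and roots $\alpha_i\in\mathbb P^1$. The map $\rho$ is defined on all of this space. Replace $\mathcal G$ by its extension by zero from the image of the stratum. The nonempty fibres of $\rho$ on the stratum have dimension $f=n+1-h$, so
\begin{equation}\label{htG}
\mathcal G\text{ has height}\leq-e-2f.
\end{equation}
Put $\mathcal E=V^{\otimes n}\otimes\Lambda_{\{\alpha_i\text{ distinct}\}}$. By (II), we must bound the $\Sy_n$-invariant compactly supported cohomology of $\iota_*(\rho^*\mathcal G\otimes\mathcal E)$ on the locus $w_1w_2\in\Pol_N^c$.

On this locus the map $\rho^*\mathcal G\otimes\iota_*\mathcal E\to\iota_*(\rho^*\mathcal G\otimes\mathcal E)$ is an isomorphism. To see this at a given point, let $\epsilon_i=1/\alpha_i$ be coordinates for the roots at infinity. Choose $h$ of the $\alpha_i$ which are finite simple roots of $w_1w_2$; this is possible as $N-2c-s\geq h$. The class of
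\[\prod_{\text{chosen}}(T-\alpha_i)\prod(1-\epsilon_iT)\pmod{w_2^k}\]
can replace the chosen roots in a system of \'etale coordinates, because the $h$ classes $1/(T-\alpha_i)$ are linearly independent modulo $w_2^k$. In the new coordinates $\rho$ does not depend on $\epsilon$, and $\mathcal E$ does not depend on the replaced coordinates. The claim follows from the K\"unneth formula.

On the support of $\rho^*\mathcal G\otimes\iota_*\mathcal E$, the condition $w_1w_2\in\Pol_N^c$ says that at most $c-e$ of the $\alpha_i$ are infinite. Call this open set $\Omega$. By \eqref{htG} and the projection formula, it suffices to show that
\begin{equation}\label{fibre}
R\Gamma_c(\Omega\cap\rho^{-1}(\text{point}),\iota_*\mathcal E)^{\Sy_n}\text{ lies in degrees}\leq2f-(c-e),
\end{equation}
for every geometric point at which $w_1\bmod w_2^k$ is a unit.

Resolve $\mathcal E$ by \eqref{OS}, and consider the term given by a colouring and a partition with $n-t$ blocks. Let $m$ be the largest number of singletons of one colour. On a diagonal, the stalk of $\iota_*\Lambda$ at a point with $a$ blocks at infinity lies in degrees $\leq a$.

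Suppose first that $m<h+c$. Then $2t>n-\nu(h+c)\geq4h+2c$. The term has height at most $t+2(n-t+1)\leq2f-c$, which suffices.

Suppose instead that $m\geq h+c$. Take invariants under permutations of these $m$ singletons, and fix the positions of the other blocks. Say that $a$ of those blocks, containing $a'\leq a+t$ indices, are at infinity, and put $c'=c-e-a'$. The fibre is empty unless $c'\geq0$ and the fixed blocks avoid the roots of $w_2$. In that case $w_1$ is a fixed polynomial times a polynomial of degree $\leq m$, which lies in a given class modulo $w_2^k$. The latter ranges over an affine space of dimension $m+1-h$, on which its top $c'+1$ coefficients are part of a coordinate system. The condition $\Omega$ removes the subspace where these all vanish.

Up to the stalk coming from the fixed blocks, the coefficient complex is $\iota_*\Lambda$, taken across the hyperplane where the leading coefficient vanishes. It has no compactly supported cohomology on the whole affine space, since $R\Gamma_c(\A^1,\iota_*\Lambda)=0$. On the removed subspace its cohomology lies in degrees $\leq2(m-h-c')+1$. So on the fibre it lies in degrees $\leq2(m+1-h-c')$. The fixed blocks vary in a space of dimension $n-t-m-a$. The total degree is therefore at most
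\[t+a+2(n-t-m-a)+2(m+1-h-c')=2f-(a+t)-2c'\leq2f-(c-e).\]
This proves \eqref{fibre}.
\end{proof}

\subsubsection{Conclusion}
Filter $X$ by the number $j$ of infinite roots. By \eqref{stalk} and (III), the graded pieces of $\widetilde K$ are the complexes $R\Gamma_c(\cP_j)\otimes\mathcal B_j$, for $0\leq j\leq c$. As $\mathcal B_j$ lies in degrees $\leq-j$, their cohomology in degrees $>-c$ is that of $K^{(j)}\otimes\mathcal B_j$. By Lemma \ref{Bj}, the group $H^i(K^{(j)}\otimes\mathcal B_j)$ has weights $\leq2\nu+i/2$ for every $i$.

Now restrict the spectral sequence of the filtration to a generalised Frobenius eigenspace of weight greater than $2\nu+(1-c)/2$. It vanishes in total degree $1-c$, so no differential enters the degrees $>-c$ from below. By Proposition \ref{vanish}, the part in degrees $>-c$ therefore has Euler characteristic zero. This Euler characteristic is the virtual multiplicity of the eigenvalue in $\bigoplus_jK^{(j)}\otimes\mathcal B_j$. Taking traces proves the theorem.\qed

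\section{The critical loci for chains of lattices}\label{sec3}

From now on $p\nmid r$. In Sections \ref{sec3} and \ref{sec4} the integer $N\geq1$ need not be prime to $r$.

\subsection{The exponential sums}

\subsubsection{Matrices}
Over any base ring, write $\mathcal O$ for the polynomials in $T$, and $\g$ for the $r\times r$ matrices of Laurent series in $T^{-1}$. Let $[\xi]_+$ denote the polynomial part, $\res$ the coefficient of $T^{-1}$, and $\langle\xi,\xi'\rangle=\res\tr(\xi\xi')$.

Give $T^mE_{ij}$ the \emph{grade} $rm+(i-j)N$. This defines a multiplicative filtration $\g_{\leq i}$, and $\g_{\leq i}^\perp=\g_{<-r-i}$. Put
\[\K=1+\g_{\leq-N-r},\qquad\K_1=1+\g_{<0},\qquad\mathsf e=\sum_iE_{i+1,i},\qquad\varphi_\tau=\mathsf e+\tau T^NE_{1r}.\]
The matrix $\varphi_\tau$ is homogeneous of grade $N$, and $\varphi_\tau^r=\tau T^N$. For $\tau\in\F_q^\times$ and a nontrivial additive character $\psi$ of $\F_q$, the formula $\theta_{\psi,\tau}(1+\xi)=\psi\langle\varphi_\tau,\xi\rangle$ defines a character of $\K$. It is fixed under conjugation by $\K_1$.

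A matrix is \emph{Hessenberg} if it is $\mathsf e$ plus an upper triangular matrix. Its determinant $w$ is $\pm\varphi_{1r}$ plus a polynomial in the other entries. So we may use $(\varphi',w)$ as coordinates, where $\varphi'$ consists of the entries $\varphi_{ij}$ with $i\leq j$ and $(i,j)\neq(1,r)$. Let $B'_N$ be the vector space of polynomial $\varphi'$ of grade $<N$. Each entry of $\varphi'$ has at least $N/r$ free coefficients. Put
\[B_N=B_N'\times\{\deg w=N\}=\{\varphi\in M_r(\mathcal O):\varphi\in\varphi_\tau+\g_{<N}\text{ for some }\tau\neq0\},\qquad b_N=\dim B_N.\]

\subsubsection{Chains}
Let $\ba\in\mathbb N^{2k}$ satisfy $\sum_{l\leq k}a_l=\sum_{l>k}a_l=d$. Consider chains of $\mathcal O$-lattices
\[\mathcal O^r=L_0\supset L_1\supset\dots\supset L_k\subset L_{k+1}\subset\dots\subset L_{2k}\]
whose $l$th step has colength $a_l$. Write $L_l^-\subset L_l^+$ for the two lattices of that step, and $f_l$ for the characteristic polynomial of $T$ on $L_l^+/L_l^-$. The chains form a tower of Quot schemes. It is smooth of dimension $2rd$, and proper over the space of $(f_l)$.

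Let $Y_\ba$ be the open subset where $L_{2k}=\gamma\mathcal O^r$ for some $\gamma=1+O(T^{-1})$. Equivalently, gluing $L_{2k}$ to the standard lattice at infinity gives the trivial bundle on $\mathbb P^1$. The matrix $\gamma$ is unique. With $g=\prod_{l>k}f_l$ we have
\[\gamma=1+R/g,\qquad\det\gamma=g^{-1}\prod_{l\leq k}f_l,\]
where $R$ is a polynomial matrix of degree $<d$. Let $E_\ba$ be the affine space of all $((f_l),R)$.

The map $\mu:Y_\ba\to E_\ba$ is proper, since $\gamma\mathcal O^r\subset L_{2k}$ is a closed condition which forces equality. Over a fixed $(f_l)$, its source has dimension $\leq2(r-1)d$, and it is the restriction to an open set of a product of convolution maps of affine Grassmannians. These are stratified semismall \cite[Lemma 4.4]{MV}. Hence $\dim Y_\ba\times_{E_\ba}Y_\ba\leq2rd$, and $\mu_*\Lambda[2rd]$ is perverse.

\subsubsection{The sums}
On $M=Y_\ba\times B_N$ consider the function $W=\langle\varphi,\gamma\rangle$, and let $Z$ be its zero locus. Define
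\begin{equation}\label{mN}
m_{N,\ba}=\frac{q^{-rd}}{(q-1)^2}\sum_{\psi\neq1}\sum_{\tau\neq0}\sum_{\substack{y\in Y_\ba(\F_q)\\ \gamma\in\K}}\theta_{\psi,\tau}(\gamma)=q^{-rd}\,\frac{q\,\#Z(\F_q)-\#M(\F_q)}{(q-1)\,\#B_N(\F_q)},
\end{equation}
and $m_N(x)=\sum_\ba m_{N,\ba}x^\ba$. The second equality is orthogonality of characters: $\gamma$ lies in $\K$ if and only if it is orthogonal to all polynomial matrices of grade $<N$. We show in Section \ref{sec5} that $m_N=M_N$ when $N$ is prime to $r$.

\subsection{The critical locus}

\begin{lem}\label{crit}
Let $y\in Y_\ba$ and $\varphi\in M_r(\mathcal O)$, over any base ring. Put $\tilde\varphi=[\varphi\gamma]_+$ and $\Phi=\gamma\tilde\varphi\gamma^{-1}$. The derivative of $W$ along $Y_\ba$ vanishes if and only if $\Phi L_l^+\subset L_l^-$ for all $l$.
\end{lem}

\begin{proof}
A tangent vector moves $L_l$ to $(1+\epsilon\xi_l)L_l$, where $\xi_0=0$. The only constraints are $\xi_l-\xi_{l-1}\in\operatorname{Hom}(L_l^-,L_l^+)$. The variation $\gamma^{-1}\delta\gamma$ is the part of $\gamma^{-1}\xi_{2k}\gamma$ of negative degree in $T$. Hence $\delta W=\langle\tilde\varphi,\gamma^{-1}\xi_{2k}\gamma\rangle=\langle\Phi,\xi_{2k}\rangle$. The annihilator of $\operatorname{Hom}(L^-,L^+)$ in $\g$ is $\operatorname{Hom}(L^+,L^-)$.
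\end{proof}

At such a point $\Phi$ is a polynomial matrix and each $f_l$ divides $\det\Phi$. Locally at a simple root of $\det\Phi$, each step is either trivial or given by $L^-_l=\Phi L^+_l$.

\begin{prop}\label{dims}
Let $\Sigma\subset E_\ba\times B_N$ be the image of the critical locus of $W$. Then $\Phi$ defines a quasi-finite map $\Sigma\to B_N$. If $c\geq1$ and $N\geq2rkc$, then the locus $\gamma\neq1$ in $\Sigma$ has dimension $\leq b_N-c-1$.
\end{prop}

\begin{proof}
We work with geometric points. Differentiating in $\varphi$ shows that $\gamma\in\K$. So $\tilde\varphi$ and $\Phi$ differ from $\varphi$ by polynomial matrices of grade $\leq-r$, and they lie in $B_N$.

For $\chi\in B_N$, let $\operatorname{Col}(\chi)$ be the matrix with columns $e_1,\chi e_1,\dots,\chi^{r-1}e_1$. It is an upper unitriangular polynomial matrix in $\K_1$, and it conjugates $\chi$ to a companion matrix. Thus $u=\gamma\operatorname{Col}(\tilde\varphi)\operatorname{Col}(\Phi)^{-1}$ commutes with $\Phi$, and
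\[u\in\K_1,\qquad u\mathcal O^r=L_{2k},\qquad ue_1=\gamma e_1.\]
The characteristic polynomial of $\Phi$ has leading form $\lambda^r-\tau T^N$, so it is separable, as $p\nmid r$. Hence $u$ is a rational function on the normalised spectral curve of $\Phi$. It takes the value $1$ at all points above infinity. Moreover $\Phi^ku^{\pm1}$ preserve $L_0$, so they are integral over $\mathcal O$. Given $\Phi$, there are therefore finitely many possibilities for the divisor of $u$, and hence for $u$. Now $u$ determines $\gamma$, and then $\varphi=[\tilde\varphi\gamma^{-1}]_+$. The $f_l$ divide $w=\det\Phi$. This proves quasi-finiteness.

For the second claim it suffices to show that $\gamma\neq1$ confines $w$ to a set of codimension $\geq c+1$. We may therefore assume that $w\in O_N^c$.

Suppose that $\det\gamma=1$. Locally at a simple root we have $L_{2k}=\Phi^mL_0$, and the determinant forces $m=0$. So $w_2^k\gamma$ is polynomial. The entries of $\gamma e_1-e_1$ have degree $<-N/r\leq-\deg w_2^k$, so they vanish. Then $u=1$, because $e_1$ is a cyclic vector for $\Phi$, and hence $\gamma=1$.

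Suppose that $\det\gamma\neq1$. List the roots $\alpha_i$ of $w$ with multiplicity, and write
\[\det\gamma=\prod_i(1-\alpha_i/T)^{m_i},\qquad|m_i|\leq k,\qquad\sum_im_i=0.\]
This is congruent to $1$ modulo $T^{-n-1}$, where $n=\lceil N/r\rceil\geq k(c+1)$. As it is not equal to $1$, the positive $m_i$ sum to more than $n$. Choose $c+1$ indices with $m_i>0$. The corresponding partial product is a polynomial of degree $\leq n$ in $T^{-1}$, so the congruence determines it from the other roots. For each of the finitely many vectors $(m_i)$, the chosen roots are thus determined by the others up to finitely many possibilities.
\end{proof}

\subsection{Vanishing cycles and weights}

Let $W$ be a function on a scheme $M$, with zero locus $i:Z\to M$. The cycle class of $0\in\A^1$ gives a natural map $i^*K\langle-1\rangle\to i^!K$. Let $\Theta_W(K)$ be its cone, regarded as a complex on $M$. Up to a shift, this is the inertia cohomology of the vanishing cycles.

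The exact functor $\Theta_W$ commutes with proper pushforward and smooth pullback. It sends ${}^pD^{\leq n}$ to ${}^pD^{\leq n+1}$, by Artin vanishing for $M\setminus Z\to M$ \cite[\S4.1]{BBD}. By purity, $\Theta_W(\Lambda)$ vanishes where $W$ is smooth. For $M=Y_\ba\times B_N$ we put
\[K_N=\bigoplus_\ba R\Gamma_c\big(M,\Theta_W(\Lambda)\big)\langle rd\rangle(b_N+1)[2b_N+1].\]

\begin{prop}\label{weights}
The complex $K_N$ lies in degrees $\leq0$, and in gradings with all $a_l\leq N$. The group $H^i(K_N)$ has weights $\leq i$, and $\tr_qK_N=(1-q^{-1})^2m_N$.
\end{prop}

\begin{proof}
After the normalising shifts, $\mu_*\Theta_W(\Lambda)=\Theta_W(\mu_*\Lambda)$ lies in ${}^pD^{\leq-b_N}$ and is supported on $\Sigma$. So for locally closed $\Sigma'\subset\Sigma$,
\begin{equation}\label{semi}
\text{its compactly supported cohomology on $\Sigma'$ lies in degrees}\leq\dim\Sigma'-b_N.
\end{equation}
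Together with Proposition \ref{dims} and $f_l\mid\det\Phi$, this gives the first sentence.

We claim that $R\Gamma(M,\Lambda_{M\setminus Z})=0$. Let $\lambda\in\Gm$ act by the substitution $T\mapsto\lambda^{-r}T$ and by the diagonal matrix $(\lambda^{-iN})_i$, so that grade $j$ is multiplied by $\lambda^{-j}$. On $B_N$, multiply further by $\lambda^N$. Then $W$ is multiplied by $\lambda^{N+r}$.

Let $E^\pm$ be the attracting and repelling loci in the smooth affine variety $E=E_\ba\times B_N$, and let $\mathcal N=\mu_*\Lambda_{M\setminus Z}$. Every point of $B_N$ is attracted, so $E^+$ is the closed set $\{\gamma-1\in\g_{\leq0}\}$. Off $E^+$ we have $\gamma\notin\K$. There $W$ is a nonconstant affine function of $\varphi$, for each fixed $y$ and $\tau$, and homotopy invariance gives $R\Gamma(E\setminus E^+,\mathcal N)=0$.

Braden's theorem \cite{Bra,Ric} identifies two complexes on the fixed locus: the $*$-pushforward of the $!$-restriction of $\mathcal N$ to $E^+$, and the $!$-pushforward of its $*$-restriction to $E^-$. The second is zero, because $W$ vanishes on $E^-$. So the cohomology of $\mathcal N$ with supports in $E^+$ vanishes too, and the claim follows.

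By duality, $R\Gamma_c(Z,i^!\Lambda)\cong R\Gamma_c(M)$. Thus there is a triangle
\[R\Gamma_c(M)\longrightarrow R\Gamma_c(M,\Theta_W(\Lambda))\longrightarrow R\Gamma_c(Z)(-1)[-1].\]
By \cite{Del}, the middle term has weights $\leq i+1$ in degree $i$. Its trace is $\#M(\F_q)-q\#Z(\F_q)$. Normalising gives the result.
\end{proof}

\section{Verifying the axioms}\label{sec4}

\subsection{Removing a hyperbolic summand}

We need a form of Kn\"orrer periodicity \cite{Kno} in which the isomorphism is canonical. Let $\pi:M\to M'$ be a smooth map of smooth varieties, of relative dimension $2n$. Let $M^\flat\subset M$ be closed, and smooth over $M'$ of relative dimension $n$. Let $W$ and $W'$ be functions with $W=\pi^*W'$ on $M^\flat$. Restriction to $M^\flat$, followed by the trace map of $M^\flat\to M'$, gives
\begin{equation}\label{kn}
\pi_!\big(\Theta_W(\Lambda)_{M^\flat}\big)\longrightarrow\Theta_{W'}(\Lambda)\langle-n\rangle.
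\end{equation}

\begin{lem}\label{knorrer}
Let $z'$ be a geometric critical point of $W'$. Suppose that the critical scheme of $W$ meets the fibre $M^\flat_{z'}$ in a single reduced point $z$. Then near $z$ there is an \'etale map $(\pi,\xi,\zeta):M\to M'\times\A^{2n}$ with
\[W=W'+\sum_i\xi_i\zeta_i,\qquad M^\flat=\{\xi=0\}.\]
Moreover \eqref{kn} is an isomorphism at $z'$.
\end{lem}

\begin{proof}
Choose local equations $\xi_i$ for $M^\flat$, and write $W-W'=\sum\xi_i\zeta_i$. Along $M^\flat_{z'}$ we have $dW=\sum\zeta_i\,d\xi_i$. The hypothesis therefore says that the $\zeta_i$ are local coordinates on this fibre, which proves the first claim.

Trace maps are transitive and compatible with \'etale maps. So it is enough to prove the second claim for $M=M'\times\A^2$. Compactify $M$ to the conic bundle
\[\varpi:\{\xi\zeta=(t-W')\upsilon^2\}\subset M'\times\A^1_t\times\mathbb P^2\longrightarrow M'\times\A^1_t.\]
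Here $W=t$, and $\varpi$ is smooth along $\upsilon=0$. Over the graph $G=\{t=W'\}$ the conic is a pair of lines, one of which is the closure of $M^\flat$. The map \eqref{kn} is obtained by applying $\Theta_t$ to the map $\varpi_*\Lambda\to\Lambda_G\langle-1\rangle$ which integrates over that line. The fibre of this map has two cohomology sheaves, namely $\Lambda$ and $\ker(R^2\varpi_*\Lambda\to\Lambda_G(-1))$. The trace map identifies the second with $\Lambda(-1)$. Both are constant on $M'\times\A^1$, so $\Theta_t$ kills them.
\end{proof}

\subsection{Removing simple roots}

Let $B$ be a smooth variety carrying a family of polynomial Hessenberg matrices $\varphi$, with $w=\det\varphi\neq0$. On $\coprod_\ba Y_\ba\times B$ let $\Theta_B$ be the graded complex $\Theta_W(\Lambda)\langle rd\rangle$. Let $\cQ_B$ be the $!$-pushforward to $B$ of its restriction to $\{\gamma=1\}$. By Lemma \ref{crit}, this restriction is supported on
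\[\Sigma_B=\{\gamma=1,\ \varphi L_l^+\subset L_l^-\text{ for all }l\}.\]

\begin{lem}\label{remove}
Let $B^{(j)}\to B$ be the \'etale map which marks $j$ distinct simple roots $\alpha_1,\dots,\alpha_j$ of $w$. There is an $\Sy_j$-equivariant isomorphism $\cQ_{B^{(j)}}\cong\cQ^0\otimes V^{\otimes j}$, where $\cQ^0$ is the contribution of the chains with all $f_l(\alpha_i)\neq0$.
\end{lem}

\begin{proof}
On $\Sigma_{B^{(j)}}$ the set $\kappa(i)=\{l:f_l(\alpha_i)=0\}$ is a colour, since $\det\gamma=1$. It is locally constant, since exactly one of $f_l$ and $w/f_l$ vanishes at $\alpha_i$.

Fix $\kappa$. Let $M$, \'etale over $Y_\ba\times B^{(j)}$, parametrise factorisations
\[f_l=f_l'\prod_{i\,:\,l\in\kappa(i)}(T-\alpha_{il})\]
subject to the following open conditions. The polynomial $\prod_lf'_l$ and the $j$ polynomials $\prod_{l\in\kappa(i)}(T-\alpha_{il})$ are pairwise coprime, and $w/(T-\alpha_i)$ does not vanish at $\alpha_{il}$. The chain then splits into chains with disjoint supports: one chain $y'$ with polynomials $f'_l$, and for each $i$ a small chain with $|\kappa(i)|$ steps of colength one. We also require $y'\in Y_{\ba'}$, where $a'_l=\deg f_l'$. This gives a smooth map $M\to M'=Y_{\ba'}\times B^{(j)}$, of relative dimension $2n=2r(d-d')$.

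Let $M^\flat$ be the locus where the ascending half of each small chain retraces its descending half. It is smooth over $M'$ of relative dimension $n$. On it $\gamma=\gamma'$, so $W=W'$.

Take a point of $\Sigma_{B^{(j)}}$ in $M'$ with all $f'_l(\alpha_i)\neq0$. On the fibre of $M^\flat$ over this point we have $\gamma=1$. By Lemma \ref{crit}, the critical scheme meets this fibre in the scheme of descending small chains with $\varphi L^+\subset L^-$ at each step. The part of $L^+/\varphi L^+$ at $\alpha_i$ has length one, so each step is forced, over any base ring. Thus the intersection is one reduced point. These points are exactly the points of $\Sigma_{B^{(j)}}$ with colouring $\kappa$.

By Lemma \ref{knorrer}, the map \eqref{kn} identifies their contribution with $\cQ^0$, up to a shift of grading. The group $\Sy_j$ acts freely on the disjoint union over $\kappa$ of these diagrams. We can therefore form \eqref{kn} on the quotient, which gives equivariance.
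\end{proof}

Since $g\gamma$ is polynomial, $W$ depends only on $\varphi\bmod g$. It thus descends to the smooth variety $\mathcal V_\ba$ of pairs consisting of a chain $y\in Y_\ba$ and a Hessenberg matrix modulo $g$.

\begin{lem}\label{local}
Let $(y,\varphi)\in\Sigma_B$, and let $w_2$ collect the multiple roots of $w$. Let $v:B\to B_1$ be a map to a smooth variety. Suppose that $(\varphi\bmod w_2^k,\,v)$ is smooth at this point of $B$, with $w_2$ held fixed. Then near $(y,\varphi)$:
\begin{enumerate}[(i)]
\item $\Theta_B$ is supported on $\{\gamma=1\}$;
\item \'etale locally, $\Theta_B$ is pulled back along a map $\varpi$ such that $(\varpi,v)$ is smooth;
\item for a fibre $B_0$ of $v$, the restriction map $\Theta_B|_{B_0}\to\Theta_{B_0}$ is an isomorphism.
\end{enumerate}
\end{lem}

\begin{proof}
Mark all the simple roots. The previous proof and Lemma \ref{knorrer} give, \'etale locally, an \'etale map over $B$ to $Y_{\ba'}\times B\times\A^{2n}$, under which $W=W'+\sum\xi_i\zeta_i$. At our point $g'$ divides $w_2^k$. So $W$ factors through a map $\varpi$ to $\mathcal V_{\ba'}\times\A^{2n}$, and $(\varpi,v)$ is smooth. Smooth base change gives (ii) and (iii).

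A nearby critical point has $\xi=0$, so that $\gamma=\gamma'$, and it maps to a critical point on $\mathcal V_{\ba'}$. Differentiating there in the matrix variable shows that $\gamma'$ is upper unitriangular. Then $\tilde\varphi$ and $\Phi$ are polynomial Hessenberg matrices, and
\[\gamma'\mathcal O^r=\gamma'\mathcal O[\tilde\varphi]e_1=\mathcal O[\Phi]e_1=\mathcal O^r.\]
Hence $\gamma'=1$, which proves (i).
\end{proof}

\subsection{The axioms}

Put $C=3kr(\nu+4)$.

\begin{prop}\label{axioms}
Let $c\geq1$ and $N\geq Cc$. The hypotheses of Theorem \ref{general} hold for
\[\cP=\cQ_{B'_N\times O_N^c}(b_N+1)[2b_N+1],\qquad K^{(j)}=K_{N-j}.\]
\end{prop}

\begin{proof}
The conditions on $K^{(j)}$ are in Proposition \ref{weights}. Axiom (I) follows from the first line of its proof, since restrictions and quasi-finite $!$-pushforwards preserve ${}^pD^{\leq-b_N}$.

For the other axioms, note that $N-c\geq2rkc$. So for $N-c\leq n,n'\leq N$, both $\varphi'\in B'_n$ and a polynomial of degree $\leq n'$ can be prescribed freely modulo any monic polynomial of degree $\leq2kc$.

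We prove (II) for $\cQ_B$, where $B=B'_n\times O^c_{n'}$ for any such $n$ and $n'$. Apply Lemma \ref{remove} to all the simple roots. Then $\cQ^0$ is the pushforward of $\Theta_B$ from the chains with $\gamma=1$ and all $f_l\mid w_2$. For these chains $\deg g\leq2kc$, so $Y_\ba\times B\to\mathcal V_\ba$ is smooth, and $\Theta_B$ is pulled back from $\mathcal V_\ba$. Also $g\mid w_2^k$. Hence both this space of chains and its map to $\mathcal V_\ba$ are pulled back along $\rho$. Base change gives $\cQ^0=\rho^*\mathcal G$.

For (III), write $O=O_{N-j}^{c-j}$. Let $B$ be the space of $(\varphi',w',v)$, where $\varphi'\in B'_N$, $w'\in O$, and $v$ is a polynomial of degree $\leq j$, prime to $w'$, with $v(0)=1$. Put $w=w'v$. This makes $B$ \'etale over $B'_N\times\Pol_N^c$. The part of $\Sigma_B$ where all $f_l$ divide $w'$ is open and closed, and it is proper over $B$. Let $\cQ^0$ be its contribution.

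Now substitute $v=\prod(1-\epsilon_iT)$. Over $\Conf_j$, Lemma \ref{remove} identifies the pullback of $\cQ_{B'_N\times O_N^c}$ with $\cQ^0\otimes V^{\otimes j}$. Lemma \ref{local} applies to the map $v$ at all points with $v=1$. By its parts (i) and (ii), together with smooth base change, the K\"unneth formula and properness, the map
\[\cQ^0\otimes\iota_*\Lambda_{\Conf_j}\longrightarrow\iota_*(\cQ^0\otimes\Lambda_{\Conf_j})\]
is an isomorphism along $\epsilon=0$. By part (iii), $\cQ^0$ restricts there to $\cQ_{B'_N\times O}$. The action of $\Sy_j$ on this restriction is trivial, because $\cQ^0$ is pulled back from $B$. So $\partial_j\cP$ has the required form, with
\[\cP_j=\cQ_{B_N'\times O}(b_N+1)[2b_N+1]\langle-j\rangle.\]

It remains to compute $H_c^*(\cP_j)$. The linear subspace $B'_{N-j}\subset B'_N$ has codimension $\delta=b_N-b_{N-j}-j$. Apply Lemma \ref{local}(iii) to the projection onto $B'_N/B'_{N-j}$. It shows that $\cQ_{B'_N\times O}$ restricts to $\cQ_{B'_{N-j}\times O}$. The cycle class of the subspace therefore gives a Gysin map
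\[R\Gamma_c(\cQ_{B'_{N-j}\times O})\langle-\delta\rangle\longrightarrow R\Gamma_c(\cQ_{B'_N\times O}).\]
That it is an isomorphism may be checked over each geometric point $w'\in O$. There, by (II), the complex is pulled back from the space of $\varphi'\bmod w_2^k$. Both $B'_{N-j}$ and $B'_N$ surject linearly onto this space, so the Gysin map is indeed an isomorphism.

Thus $R\Gamma_c(\cP_j)$ is the contribution to $K_{N-j}$ of the locus $\{\gamma=1,\ w\in O\}$. By Proposition \ref{dims}, applied to $N-j$, the open locus $\{\gamma\neq1\}$ and the closed locus $\{\gamma=1,\ w\notin O\}$ of $\Sigma$ have dimension $\leq b_{N-j}-(c-j)-1$. By \eqref{semi}, removing them does not change the cohomology in degrees $>j-c$.
\end{proof}

\section{Application to moments}\label{sec5}

\subsection{The Petersson formula}

In this subsection $N$ is prime to $r$ and $\theta=\theta_{\psi,\tau}$. Let $U=1+\mathfrak n$ be the upper unitriangular group over $F_\infty$, with the character $1+\xi\mapsto\psi\langle\mathsf e,\xi\rangle$. Let $\mathfrak b=\mathfrak n^\perp$ be the upper triangular matrices, and $\mathrm{Mir}$ the group of invertible matrices with last row $e_r^*$.

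The ring $\g_{\leq0}$ is a minimal hereditary order, and $\K$ is its congruence subgroup of level $N+r$. The characters of this level given by fundamental strata are the conjugates of the $\theta_{\psi,\tau}$ by constant diagonal matrices. We use the following consequence of the theory of strata \cite{Car,Bus}. For fixed $\psi$, an irreducible representation of $\GL_r(F_\infty)$ is supercuspidal of conductor exponent $N+2r$ if and only if it contains some $\theta_{\psi,\tau}$, and then $\tau$ is unique.

Give the Whittaker model of such a unitary representation the invariant norm $\|\mathcal W\|^2=\int_{U\backslash\mathrm{Mir}}|\mathcal W|^2$.

\begin{lem}\label{whit}
On the $(\K,\theta)$-eigenspace of the Whittaker model, the functional $\mathcal W\mapsto\mathcal W(1)$ has nonzero norm. This norm depends neither on the representation nor on $\tau$.
\end{lem}

\begin{proof}
Let $\mathfrak h$ be either $\g_{\leq-N-r}$ or $\mathfrak h_1=\mathfrak n_{<0}+\g_{\leq-N-r}$. In both cases $\mathfrak h$ is an algebra with $\mathfrak h^2\perp\varphi_\tau$. So $1+\xi\mapsto\psi\langle\varphi_\tau,\xi\rangle$ is a character of $1+\mathfrak h$.

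Suppose that $\mathcal W$ transforms by this character, and that $\mathcal W(g)\neq0$ for some $g\in\mathrm{Mir}$. Then $\varphi_\tau-g^{-1}\mathsf eg$ annihilates $\mathfrak h\cap g^{-1}\mathfrak ng$. So there is $\varphi\in\varphi_\tau+\mathfrak h^\perp$ such that $g\varphi g^{-1}$ is Hessenberg. Let $\operatorname{Row}(\varphi)$ be the matrix whose $i$th row is $e_r^*\varphi^{r-i}$. Then $\operatorname{Row}(\varphi)g^{-1}=\operatorname{Row}(g\varphi g^{-1})$ lies in $U$, so $g\in U\operatorname{Row}(\varphi)$.

In the first case $\mathfrak h^\perp=\g_{<N}$, so $\operatorname{Row}(\varphi)\in\K_1$. A nonzero eigenvector does not vanish identically on $\mathrm{Mir}$, hence not on $\K_1$. As $\K_1$ preserves the eigenspace, the functional is nonzero.

The functional factors through the orthogonal projection to the eigenspace of $1+\mathfrak h_1$, so we may compute its norm there. We have $\mathfrak h_1^\perp=\mathfrak b_{<N}+\g_{\leq-r}$. So in the second case $\varphi$ is congruent modulo $\g_{\leq-r}$ to a Hessenberg matrix $\chi\in\varphi_\tau+\g_{<N}$. It follows that $\operatorname{Row}(\varphi)\in\operatorname{Row}(\chi)\K\subset U\K$. Hence $\mathcal W|_{\mathrm{Mir}}$ is supported on $U(\mathrm{Mir}\cap\K)$, where its absolute value is constant. Thus $\|\mathcal W\|^2$ is $|\mathcal W(1)|^2$ times a fixed volume.
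\end{proof}

\begin{prop}\label{petersson}
If $N$ is prime to $r$, then $M_N=m_N$.
\end{prop}

\begin{proof}
Let $\mathcal C$ be the space of functions on $\GL_r(F)\backslash\GL_r(\A_F)$ which are spherical at the finite places, invariant under $T\in F_\infty^\times$, and $(\K,\theta)$-equivariant.

These functions are cuspidal. Otherwise $\theta$ would be trivial on the intersection of $\K$ with the unipotent radical of some maximal parabolic over $F_\infty$. Then $\varphi_\tau+\g_{<N}$ would meet the Lie algebra of that parabolic. But all eigenvalues of an element of this coset have valuation $-N/r$, so its characteristic polynomial is irreducible. Hence $\mathcal C$ is finite-dimensional \cite{Har}. By multiplicity one, it is the orthogonal sum of the corresponding eigenspaces $\pi^\theta$ of the $\pi\in\mathcal F_N$.

The unitriangular matrices with off-diagonal entries in $T^{-1}\F_q[[T^{-1}]]$ lie in $\K$. They represent $U$ modulo its polynomial points, and on them $\theta$ is the generic character. So for $f\in\mathcal C$ the value $f(1)$ equals the global Whittaker coefficient $\mathcal W_f(1)$. For $f\in\pi^\theta$, the Rankin--Selberg formula \cite[\S4]{JS} says that $\|f\|^2$ is a constant multiple of $\omega_\pi^{-1}\|\mathcal W_f\|^2$, with the constant independent of $\pi$. By Lemma \ref{whit}, the sum of $|f(1)|^2$ over an orthonormal basis of $\pi^\theta\neq0$ is therefore a constant multiple of $\omega_\pi$, with the constant independent of $\pi$ and $\tau$.

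View the elements of $\mathcal C$ as functions of a lattice and an element of $\GL_r(F_\infty)$. Let $f_0\in\mathcal C$ be supported on the orbit of $(\mathcal O^r,1)$, with value $1$ there. It exists because $\theta$ is trivial on $\K\cap\GL_r(\mathcal O)$, and up to a constant it represents evaluation at $1$. Let $\mathcal T_\ba$ be the Hecke operator which sums over all chains with colengths $\ba$, and let $\lambda_\pi(\ba)$ be its eigenvalue. Then
\[\text{const}\cdot\sum_{\pi^\theta\neq0}\omega_\pi\lambda_\pi(\ba)=(\mathcal T_\ba f_0)(1)=\sum_{y\in Y_\ba(\F_q),\ \gamma\in\K}\bar\theta(\gamma).\]
For the last step we use that every element of $\K$ is the product of an element $1+O(T^{-1})$ of $\K$ and an element of $\K\cap\GL_r(\mathcal O)$. This follows by successive approximation in the grade.

Taking $\ba=0$ determines the constant. By Tamagawa's formula for $L(s,\pi)$ in terms of sublattices, $q^{-rd}\lambda_\pi(\ba)$ is the coefficient of $x^\ba$ in $\prod_{l\leq k}\mathcal L(x_l,\pi)\prod_{l>k}\mathcal L(x_l,\tilde\pi)$. The integral over $U(1)$ selects the $\ba$ with $\sum_{l\leq k}a_l=\sum_{l>k}a_l$. Averaging over $\tau$ and $\psi$ gives \eqref{mN}.
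\end{proof}

\subsection{From large $q$ to fixed $q$}

Define polynomials $H_N(x)$ by
\[H(z,x)=\sum_NH_N(x)z^N=\prod_S(1-x_Sz)\sum_{N\geq1}m_N(x)z^N.\]
They have degree $\leq N$ in each variable. Put $\eta=1/(16C)$.

\begin{prop}\label{recurrence}
There is $C_1=C_1(r,k)$ such that, for every $q$ prime to $r$ and every $N\geq1$, the coefficients of $H_N$ have absolute value at most $C_1^Nq^{\nu+1-4\eta N}$.
\end{prop}

\begin{proof}
First fix $p$ and $N$, and let $q\to\infty$. By Proposition \ref{weights} and Lemma \ref{Bj} we have $m_n=O(1)$ and $\beta_j=O(q^{\nu-j/2})$. Apply Theorem \ref{general} and Proposition \ref{axioms} with $c=\lfloor N/C\rfloor$; if $c=0$, the bounds just stated suffice. We obtain
\[\sum_{j<N}\beta_jm_{N-j}=O(q^{\nu+1-4\eta N}).\]
Since $1-x_Sz=\prod_P(1-(x_Sz/q)^{\deg P})$, the quotient of $\prod_S(1-x_Sz)$ by \eqref{beta} is an Euler product. Its factor at $P\neq T$ has no term linear in $(z/q)^{\deg P}$. So its $j$th coefficient is $O(q^{-j/2})$. Multiplying by this quotient gives
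\begin{equation}\label{largeq}
H_N=O_{p,N}(q^{\nu+1-4\eta N}).
\end{equation}

Next we show that, for $q=p^m$, each coefficient of $(1-q^{-1})^2H_N$ is a sum of at most $e^{O_{r,k}(N)}$ terms $\pm\lambda^m$. By \eqref{mN} it is enough to show this for $\#M(\F_q)$ and $\#Z(\F_q)$, when all $a_l\leq N$.

Describe the steps of a chain by matrices $h_l$ in Hermite normal form, so that $L_{2k}=h_1\cdots h_kh_{k+1}^{-1}\cdots h_{2k}^{-1}\mathcal O^r$. Fixing the degrees of the diagonal entries divides the chains into at most $(N+1)^{2kr}$ affine spaces. A chain lies in $Y_\ba$ exactly when
\[(g+R)\,G\,h_{2k}\cdots h_{k+1}=g\,h_1\cdots h_k\]
has a solution in polynomial matrices $R$ and $G$ with $\deg R<d$. Comparing degrees of determinants shows that such a $G$ is unimodular. The solution is unique, and $\deg G=O_{r,k}(N)$. Finally, $W$ is the coefficient of $T^{d-1}$ in the remainder of $\tr(\varphi R)$ modulo $g$. So $M$ and $Z$ have the same point counts as unions of polynomially many varieties, each defined by $O_{r,k}(N)$ equations of degree $O_{r,k}(1)$ in $O_{r,k}(N)$ variables.

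By \cite[Theorem 12]{Katz}, a subscheme of $\A^n$ defined by $n'$ equations of degree $\leq\delta$ has total compactly supported Betti number at most $3(\delta+2)^{n+n'}$. The trace formula now gives the bound on the number of terms.

After cancelling opposite terms, \eqref{largeq} forces every remaining $\lambda$ to satisfy $|\lambda|\leq p^{\nu+1-4\eta N}$. The proposition follows.
\end{proof}

\subsection{The main term}

\begin{lem}\label{diag}
For fixed $\ba$ and all large $N$, the number $m_{N,\ba}$ is the coefficient of $x^\ba$ in $D(x)$.
\end{lem}

\begin{proof}
For $N\geq rd$, the matrix $\gamma=1+R/g$ lies in $\K$ if and only if it is upper unitriangular, and then $\theta_{\psi,\tau}(\gamma)=\psi\langle\mathsf e,\gamma\rangle$. The rational unitriangular matrices of the form $1+O(T^{-1})$ represent the restricted product of the quotients $U(F_P)/U(\mathcal O_P)$. By the residue theorem, the character is a product of unramified generic characters. So the limit of \eqref{mN} is an Euler product, whose factors are integrals of spherical Hecke functions over $U(F_P)$ against such a character.

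By the Shintani--Casselman--Shalika formula, in the form of \cite[\S5]{FGKV}, this integral is $1$ for the unit of the Hecke algebra. It is $0$ for the function whose Satake transform is a nontrivial irreducible character. It is therefore the Haar integral of the Satake transform over the compact group $U(r)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Take $q_0=C_1^{1/(2\eta)}$. For $q\geq q_0$, the coefficients of $H_N$ are $O_q(q^{-2\eta N})$. So $H$ is holomorphic in a neighbourhood of the set where $|z|\leq q^\eta$ and $x$ satisfies the hypothesis of the theorem. For such $x$ we have $|x_S^{-1}|\leq q^{\eta/2}$. Move the contour in Cauchy's formula for $m_N$ to $|z|=q^\eta$. This gives, uniformly in $x$,
\begin{equation}\label{res}
m_N(x)=\sum_Sc_S(x)\,x_S^N+O(q^{-\eta N}),\qquad c_S(x)=\frac{H(x_S^{-1},x)}{\prod_{S'\neq S}(1-x_{S'}/x_S)}.
\end{equation}
The sum is holomorphic in $x$, since it is a contour integral around all the poles.

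Suppose that all $|x_l|$ are equal and slightly less than $1$. Then $z=1$ is the unique pole nearest the origin, so $m_N\to c_\emptyset$ uniformly on this torus. By Lemma \ref{diag} and analytic continuation, $c_\emptyset=D$.

For $\pi\in\mathcal F_N$, the functional equation \cite{GJ} gives
\[\mathcal L(u,\pi)\mathcal L(v,\tilde\pi)=(uv)^N\mathcal L(v^{-1},\pi)\mathcal L(u^{-1},\tilde\pi).\]
By Proposition \ref{petersson}, it follows that $m_N(x)=x_S^Nm_N(x^S)$ for $N\equiv1\pmod r$. As $S'$ varies, the monomials $x_S(x^S)_{S'}$ are a permutation of the $x_{S'}$. For generic $x$ on the unit torus their $r$th powers are distinct. Comparing the two expansions \eqref{res} along this progression therefore gives $c_S(x)=c_\emptyset(x^S)=D(x^S)$. Proposition \ref{petersson} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
At $x=(1,\dots,1)$ the main term of \eqref{res} comes from a single pole at $z=1$, so it is a polynomial $Q(N)$. To find its leading term, put $x_l=e^{\xi_l/N}$ with $|\xi_l|=l$. On this torus, $N^{-k^2}\sum_Sx_S^ND(x^S)$ converges uniformly to $A(1,\dots,1)$ times a function which does not depend on $A$. By Cauchy's formula the same holds at $\xi=0$.

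If $A$ is replaced by $1$, the sum becomes the corresponding shifted moment of characteristic polynomials on $U(N)$ \cite{BG}. Its value at $\xi=0$ is asymptotic to $N^{k^2}\prod_{j<k}j!/(j+k)!$ by \cite{KS}. Finally, $A(1,\dots,1)$ is the Euler product in the statement, and it is positive.
\end{proof}

\end{document}
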